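\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Modular curvature in higher genus]{Modular curvature for noncommutative Riemann surfaces of higher genus}
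\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gauss--Bonnet theorem, the curvature formula and the Polyakov formula for the noncommutative two-torus are extended to noncommutative Riemann surfaces of every genus $g\ge2$, realized by equivariant Berezin quantization with small Planck constant. These algebras are non-amenable, and the pseudodifferential calculus of the torus has to be replaced by a calculus of operator-valued symbols on the light cone. The curvature is the sum of an explicit density and of a singular trace carried by the closed geodesics. Its total mass is $\chi/6$ for every Weyl factor. Two properties of the torus are lost. The Ray--Singer determinant is unbounded above and below among metrics of fixed area, and Morita invariance is broken by an explicit anomaly. Both properties are recovered for equivalence bimodules of rank tending to infinity, where the normalized determinant converges to an entropy functional whose only critical point is the hyperbolic metric.
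\end{abstract}

\maketitle

\section*{Introduction}

The conformal geometry of the noncommutative two-torus rests on a short list of theorems about the Laplacian $k\Delta k$ attached to a noncommutative Weyl factor $k$. Connes and Tretkoff \cite{CT} proved the Gauss--Bonnet formula. The curvature itself was computed by Connes and Moscovici \cite{CM} and by Fathizadeh and Khalkhali \cite{FK}. The paper \cite{CM} also contains the analogue of Polyakov's formula for the determinant, and that of the extremal theorem of Osgood, Phillips and Sarnak \cite{OPS}. Lesch and Moscovici \cite{LM} passed to Heisenberg bimodules and found that the gradient of the determinant is Morita invariant.

The torus has Euler characteristic zero, and the need for a theory in higher genus is pointed out in the survey \cite{FKs}. The closest results known to us concern matrix-valued functions on an ordinary surface \cite{KS} and deformations along torus actions \cite{Liu}. Suitable algebras have been available for a long time. They arise from Berezin's quantization of the disc \cite{Ber}, made equivariant under a Fuchsian group $\Gamma$, and were studied by Klimek and Le\'sniewski \cite{KL}, R\u adulescu \cite{Rad}, and Natsume and Nest \cite{NN}; a different deformation is given in \cite{Bie}. The difficulty is that they are Morita equivalent to twisted group algebras of the non-amenable group $\Gamma$. By Connes' theorem \cite{Con}, a finitely summable spectral triple with bounded commutators produces a hypertrace. One cannot therefore expect a calculus in which the Weyl factor commutes with the leading symbol of the Laplacian, and all the computations just quoted depend on such a calculus.

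In this paper we develop the theory for these algebras. The analogy with the torus is best seen in the following way. The operators on Fock space which commute with a lattice of magnetic translations form a noncommutative torus, and the intertwiners between Fock spaces with different Planck constants form Heisenberg bimodules. Replacing the plane by the disc, one obtains the commutant of $\Gamma$ on a weighted Bergman space $H_t$, and bimodules $\cE_s$ of intertwiners $H_s\to H_t$. The Casimir operator gives a Laplacian $\Delta_s$ on $\cE_s$. As on the torus, it is isospectral to its classical counterpart. The case $s=t$ is the Laplacian on functions.

Our first result (Theorem \ref{T-curv}) is the heat expansion of $k\Delta_sk$ through the constant term, with a formula for that term. It implies the Gauss--Bonnet theorem (Theorem \ref{T-GB}), which for the Laplacian on functions reads
\[
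 \zeta_{k\Delta k}(0)+1=\frac{2-2g}{6}\qquad\text{for every Weyl factor }k .
\]
It also implies an exact formula for the Ray--Singer determinant (Theorem \ref{T-det}). Besides the classical terms this formula contains three functionals of $h=\log k^2$. The first, $S$, has the form of a difference of relative entropies and is multiplied by the rank of the bimodule. It is non-negative and its only critical points are the scalars (Theorem \ref{T-extr}). The second, $W$, does not depend on the bimodule, and it is the obstruction to Morita invariance of the local curvature (Theorem \ref{T-Mor}). The third is a sum over closed geodesics of delocalized traces in the sense of Lott \cite{Lott}. It is discontinuous in the operator norm, and as a result the theorem of Osgood, Phillips and Sarnak is false on each of the bimodules (Theorem \ref{T-unb}), although it holds in the limit of large rank.

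The main tool is a symbol calculus in which only the factor $H_s$ is treated semiclassically. The leading symbol of the Laplacian is then a parabolic generator of $\mathfrak{su}(1,1)$ acting on $H_t$. It is unbounded, has no bounded inverse, and does not commute with $k$. Symbols are $\Gamma$-equivariant functions on the light cone, so the role of the cosphere bundle is played by the type III space $S^1/\Gamma$, \emph{cf.} \cite{CM3}. The resolvent recursion is modelled on \cite{CT,LM}, and the variational passage from the heat expansion to the Gauss--Bonnet and Polyakov formulas is that of \cite{CM}.

We assume throughout that the inverse Planck constant satisfies $t>202$. The number comes from a crude count of derivatives and does not depend on the surface. It excludes no Morita class, since that class is unchanged under $t\mapsto t+2$. No smallness is assumed of $h$.

Section \ref{S1} states the results and deduces most of them from the heat expansion. Section \ref{S2} sets up the symbol calculus, Section \ref{S3} constructs the parametrix, and Section \ref{S4} computes its trace. Section \ref{S5} proves that the determinant is unbounded. Appendix \ref{App} contains the facts about the bimodules and the trace formula which are used along the way.

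\section{Background and main results}\label{S1}

\subsection{The quantized disc}
Let $\D$ be the unit disc with the metric of curvature $-1$, distance $d$ and area element $dA$, and let $G=PSU(1,1)$. Scalar products are linear in the second variable. For $t>1$ put $d\nu=\frac{t-1}{4\pi}dA$, and let $H_t$ be the space of holomorphic functions with $\int|f|^2(1-|z|^2)^td\nu<\infty$. The universal cover of $G$ acts irreducibly on $H_t$ by $\pi_t(\sigma^{-1})f=(\sigma')^{t/2}f\circ\sigma$. In the orthonormal basis $e_n$ of normalized monomials, the complexified Lie algebra is spanned by
\[
 L_0e_n=(n+\tfrac t2)e_n,\qquad L_+e_n=\sqrt{(n+1)(n+t)}\,e_{n+1},\qquad L_-=L_+^* .
\]
We write $H^m=\Dom L_0^m\subset H_t$, with norm $\|\cdot\|_m$. The normalized reproducing kernels $\ve_z$ satisfy $|\ip{\ve_z,\ve_{z'}}|=\cosh(d(z,z')/2)^{-t}$. An operator $a$ has the kernel $a(z,z')=\ip{\ve_z,a\ve_{z'}}$. The Toeplitz operators are $T_f=\int f(z)\,\ve_z\otimes\ve_z^*\,d\nu(z)$, and $T_1=1$.

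The positive generators of the parabolic subgroups are the multiples $Y=yN_\xi$, $y>0$, of
\[
 N=N_\xi=2L_0-e^{i\xi}L_+-e^{-i\xi}L_-,\qquad \xi\in\mathbb R/2\pi\mathbb Z .
\]
They fill the forward light cone $\cC$, on which $G$ acts by conjugation, preserving $dy\wedge d\xi$. With $N'=\partial_\xi N$ one has
\begin{equation}\label{E-N}
 [N,N']=2iN,\qquad \int_0^{2\pi}N_\xi^{-1}\,\frac{d\xi}{2\pi}=\frac1{t-1};
\end{equation}
for the second identity see \S\ref{SS-w}. For an operator-valued function $T$ on $\cC$ we put
\[
 \E(T)=(t-1)\int_0^{2\pi}\!\!\int_0^\infty T(y,\xi)\,\frac{dy\,d\xi}{2\pi}.
\]

\subsection{The noncommutative surface and its bimodules}
Let $\Sigma=\Gamma\backslash\D$ be a closed surface of genus $g\ge2$, with a relatively compact fundamental domain $F$. Put $|\gamma|=e^{d(0,\gamma0)}$, so that $\sum_\Gamma|\gamma|^{-m}<\infty$ for $m>1$. Each $\gamma\ne1$ has a translation length $\ell(\gamma)$. We lift $\gamma$ to the universal cover along its hyperbolic one-parameter group. This lift is compatible with conjugation and inversion.

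The commutant $\cM_t=\pi_t(\Gamma)'$ is a factor of type II$_1$ \cite{Rad}. Put
\[
 \tr_F(a)=\int_F a(z,z)\,d\nu(z),\qquad \tau=\frac{\tr_F}{(t-1)(g-1)} .
\]
Then $\tau$ is the normalized trace of $\cM_t$. From now on $t>202$. As the algebra of smooth elements we take the set $\cA$ of all $a\in\cM_t$ such that
\begin{equation}\label{E-A}
 \sup_z\int|a(z,z')|\,e^{100\,d(z,z')}\,d\nu(z')<\infty ,
\end{equation}
and likewise for $a^*$. The larger of the two suprema is a norm which makes $\cA$ a Banach $*$-algebra with unit. It contains $T_f$ for all $f\in L^\infty(\Sigma)$.

Let $s>1$ be such that $\mu=(t-s)/2$ is an integer. Then $G$ acts on operators $x:H_s\to H_t$ by $U(\sigma)x=\pi_t(\sigma)x\pi_s(\sigma)^*$. The bounded $\Gamma$-invariant operators form a Morita equivalence $(\cM_t,\cM_s)$-bimodule $\cE_s$, of rank $\rk\cE_s=\frac{s-1}{t-1}$ over $\cM_t$. Let $\cH_s$ be its completion for the scalar product $\ip{T,T'}=\tr_F(T'T^*)$. The factor $\cM_t$ acts on $\cH_s$ by left multiplication. We abbreviate
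\[
 \kappa=\tfrac12(t-1)(s-1)=\tfrac12(t-1)^2\rk\cE_s .
\]
The Casimir element $C=L_0^2-\frac12(L_+L_-+L_-L_+)$ equals $t(t-2)/4$ on $H_t$. Hence $\Omega=\mu^2-U(C)$ is given by
\begin{equation}\label{E-Om}
 \Omega x=2L_0xL_0-L_+xL_--L_-xL_+-(\kappa-\tfrac12)x .
\end{equation}

Consider the functions $f$ on $\Gamma\backslash G$ for which $f(\sigma)U(\sigma)(e_0\otimes e_0^*)$ depends only on $\sigma0\in\D$. They are the sections of a power, of exponent $\pm\mu$, of the canonical bundle of $\Sigma$, and $\mu^2-C$ acts on them as the Bochner Laplacian $\nabla^*\nabla$. Integration against $d\nu$ gives, for bounded $f$, an element $T_f\in\cE_s$.

\begin{prop}\label{P-Lap}
The map $f\mapsto T_f$ is injective, and $\cH_s$ is the orthogonal sum of the images of the eigenspaces of $\nabla^*\nabla$.
\end{prop}

The proof is recalled in Appendix \ref{App}. We define $\Delta_s$ by $\Delta_sT_f=T_{\nabla^*\nabla f}$ on eigensections. It is a self-adjoint realization of \eqref{E-Om}, isospectral to $\nabla^*\nabla$. Its kernel is $\mathbb C1$ for $s=t$, and zero otherwise.

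\subsection{Weyl factors and curvature}
Let $h=h^*\in\cA$, and put $k=e^{h/2}$, $w=e^{-h}$. Replacing $\tau$ by the weight $\tau(w\,\cdot)$ while keeping the energy form leads, up to unitary equivalence, to the Laplacian
\[
 \Delta_{s,k}=k\Delta_sk .
\]
To describe its curvature we need two functions on the cone,
\begin{equation}\label{E-RB}
 R=R_h=(yN+w)^{-1},\qquad B=B_h=\frac{iy}2\,\bigl(RN'RNR-RNRN'R\bigr).
\end{equation}
By Lemma \ref{L-words}, $\E(R^2)$ and $\E(B)$ converge on $H^{33}$ and define elements of $\cM_t$.

\begin{theorem}[Curvature]\label{T-curv}
For $a\in\cA$ and $u\searrow0$,
\begin{equation}\label{E-heat}
 \Tr\bigl(ae^{-u\Delta_{s,k}}\bigr)=\frac{g-1}{u}\,\tau(ak^{-2})+(g-1)\,\tau(a\,\cK_{s,k})+\Lambda_s(a)+O(u^{1/2}),
\end{equation}
uniformly for $a$ and $h$ in bounded subsets of $\cA$. The curvature density is
\begin{equation}\label{E-K}
 \cK_{s,k}=\kappa\,\bigl(k^{-1}\E(R^2)\,k^{-1}-1\bigr)+k^{-1}\,\E\bigl(B-\tfrac12R^2\bigr)\,k^{-1}.
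\end{equation}
The functional
\begin{equation}\label{E-Lam}
 \Lambda_s(a)=\sum_{\gamma\ne1}\Theta_s(\gamma)\tr_F\bigl(\pi_t(\gamma)a\bigr),\qquad
 \Theta_s(\gamma)=\frac{e^{-s\ell(\gamma)/2}}{1-e^{-\ell(\gamma)}},
\end{equation}
is a continuous trace on $\cA$, independent of $k$.
\end{theorem}

The proof occupies Sections \ref{S2}--\ref{S4}. To draw the consequences we use the von Neumann algebra of bounded measurable $\Gamma$-equivariant functions $T:\cC\to\mathcal B(H_t)$. It contains $\cM_t$ and $R$, and it carries the weight
\[
 \cT(T)=\frac1{g-1}\int_\cC\tr_F(T)\,\frac{dy\,d\xi}{2\pi}=\tau(\E T).
\]
This weight is a trace. Indeed $\cT(TT^*)$ and $\cT(T^*T)$ are integrals of the same $\Gamma$-invariant function $|T(Y)(z,z')|^2$ over two fundamental domains in $\cC\times\D\times\D$.

The operator $yR=(N+w/y)^{-1}$ increases from $0$ to $N^{-1}$ and has derivative $RwR$. Thus \eqref{E-N} gives
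\begin{equation}\label{E-RwR}
 \E(RwR)=1,\qquad \cT(R^2)\le\|w^{-1}\| .
\end{equation}
For $h=0$ we have $yNR_0=1-R_0$, so that
\begin{equation}\label{E-B0}
 B_0=\tfrac i2R_0[R_0,N']R_0=yNR_0^4=\psi(R_0),\qquad\psi(r)=r^3-r^4 .
\end{equation}
For any polynomial $\phi$ divisible by $r^2$, \eqref{E-N} also gives
\begin{equation}\label{E-phi}
 \E(\phi(R_0))=\int_0^1\phi(r)\,\frac{dr}{r^2}.
\end{equation}
In particular $\cK_{s,1}=\frac16-\frac12=-\frac13$. The constant heat coefficient of $\nabla^*\nabla$ is $\chi(\Sigma)/6=-(g-1)/3$, and comparison with \eqref{E-heat} shows that $\Lambda_s(1)=0$.

Let $P_k$ be the projection onto $\ker\Delta_{s,k}$. By \eqref{E-heat} and the Mellin transform, the function $\zeta_k(a,z)=\Tr(a(1-P_k)\Delta_{s,k}^{-z})$ extends holomorphically to $\Re z>-\frac12$, $z\ne1$, and
\begin{equation}\label{E-z0}
 \zeta_k(a,0)=(g-1)\tau(a\cK_{s,k})+\Lambda_s(a)-\Tr(aP_k).
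\end{equation}
We omit $a$ when it is $1$.

\begin{theorem}[Gauss--Bonnet]\label{T-GB}
For every Weyl factor $k$ and every bimodule $\cE_s$,
\[
 \zeta_k(0)+\dim\ker\Delta_{s,k}=(g-1)\,\tau(\cK_{s,k})=\frac{\chi(\Sigma)}6 .
\]
\end{theorem}

\begin{proof}
The resolvent of $\Delta_{s,k^\theta}$ is analytic in $\theta$. By min-max, the logarithms of its ordered non-zero eigenvalues are Lipschitz in $\theta$, with constant $\|h\|$. Along an analytic branch with unit eigenvector $\eta$ one has $\dot\lambda=\lambda\ip{\eta,h\eta}$. Summing over the eigenvalues we get
\begin{equation}\label{E-var}
 \zeta_k(z)-\zeta_1(z)=-z\int_0^1\zeta_{k^\theta}(h,z)\,d\theta
\end{equation}
for $\Re z>1$. Since \eqref{E-heat} is uniform in $\theta$, this identity continues to $z=0$. Hence $\zeta_k(0)=\zeta_1(0)$, and \eqref{E-z0} gives the rest.
\end{proof}

\subsection{The Ray--Singer determinant}
Put $\log\Det\Delta_{s,k}=-\zeta_k'(0)$, and define
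\begin{align*}
 S(h)&=\tau(h)+\cT(R_0-R_h),\\
 W(h)&=\int_0^1\tau\Bigl(he^{-\theta h}\,\E\bigl(\tfrac12R_{\theta h}^2-B_{\theta h}\bigr)\Bigr)d\theta-\tfrac13\tau(h).
\end{align*}
Neither functional depends on $s$. Since $R_0-R_h=R_0(w-1)R_h$, the estimate \eqref{E-RwR} shows that $S$ is defined for all self-adjoint $h\in\cM_t$. By the resolvent identity it is continuously differentiable, and along any smooth path
\begin{equation}\label{E-dS}
 \dot S=\cT(\dot wR^2)-\tau(w^{-1}\dot w).
\end{equation}

\begin{theorem}[Polyakov formula]\label{T-det}
With $\delta_{st}$ the Kronecker symbol,
\[
 \log\frac{\Det\Delta_{s,k}}{\Det\Delta_s}
 =\delta_{st}\log\tau(e^{-h})+\frac{\chi(\Sigma)}6\,\tau(h)+\Lambda_s(h)-(g-1)\bigl(\kappa S(h)+W(h)\bigr).
\]
\end{theorem}

\begin{proof}
By \eqref{E-var} the left side equals $\int_0^1\zeta_{k^\theta}(h,0)\,d\theta$. Insert \eqref{E-z0}. For $s=t$ the kernel of $\Delta_{s,k^\theta}$ is spanned by $k^{-\theta}$, so $-\Tr(hP_{k^\theta})=\partial_\theta\log\tau(e^{-\theta h})$. By \eqref{E-K} and \eqref{E-dS},
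\[
 \tau(h\cK_{s,k^\theta})=-\partial_\theta\bigl(\kappa S(\theta h)+W(\theta h)\bigr)-\tfrac13\tau(h).\qedhere
\]
\end{proof}

\begin{theorem}[Positivity]\label{T-extr}
For self-adjoint $h\in\cM_t$ one has $S(h)\ge0$. The following are equivalent: $S(h)=0$; $h$ is a critical point of $S$; $h$ is a scalar.
\end{theorem}

\begin{proof}
Taking $\dot w=w$ in \eqref{E-dS} and using \eqref{E-RwR}, we see that $S$ is invariant under scaling of $w$. By \eqref{E-phi} the scalars are critical points, and $S$ vanishes there. In the direction $\dot w=1$,
\begin{equation}\label{E-sq}
 \dot S=\cT(R^2)-\cT(w^{-1}RwR)=-\tfrac12\,\cT\bigl(|kRk^{-1}-k^{-1}Rk|^2\bigr)\le0 .
\end{equation}
Thus $S$ is non-increasing along the ray $w+x$, $x\ge0$. By scale invariance it tends to $0$ as $x\to\infty$. Hence $S\ge0$.

If $S(h)=0$, or if $h$ is critical, then \eqref{E-sq} vanishes at $w$. In that case $w$ commutes with $R$, and therefore with $N_\xi$, for almost all $\xi$. Since $\pi_t$ is irreducible, $w$ is a scalar.
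\end{proof}

\begin{remark}
Put $\rho=N^{-1}$. Formally,
\[
 \int_0^\infty(R_0-R_h)\,dy=\rho^{1/2}\bigl(\log(\rho^{1/2}w\rho^{1/2})-\log\rho\bigr)\rho^{1/2}.
\]
So $S$ is the relative entropy of $\tau$ with respect to $\tau(w\,\cdot)$, minus that of $\rho$ with respect to $\rho^{1/2}w\rho^{1/2}$. For matrices its positivity is an inequality of Hiai and Petz \cite{HP}. This interpretation is not used below.
\end{remark}

On the torus, the scale invariant part of the logarithm of the determinant is proportional to the rank of the bimodule, up to an additive constant. This is the Morita invariance of \cite{LM}. Here the corresponding local functional is $\kappa S+W$.

\begin{theorem}[Morita anomaly]\label{T-Mor}
Let $h=h^*\in\cA$ be non-scalar. The functions $S(\theta h)$ and $W(\theta h)$ are stationary at $\theta=0$, and their second derivatives there satisfy
\[
 \ddot S>0,\qquad -\ddot S\le\ddot W\le-\tfrac7{32}\,\ddot S .
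\]
Thus $\kappa\ddot S+\ddot W>0$ when $\kappa>1$, and the functionals $(\kappa S+W)/\rk\cE_s$ have different gradients for different $s$. On the other hand,
\[
 \lim_{s\to\infty}\frac1{\rk\cE_s}\log\frac{\Det\Delta_{s,k}}{\Det\Delta_s}=-\frac{(g-1)(t-1)^2}2\,S(h)<0 .
\]
\end{theorem}

\begin{proof}
The limit follows from Theorems \ref{T-det} and \ref{T-extr}, because $\Lambda_s(h)\to0$. Stationarity follows from \eqref{E-B0} and \eqref{E-phi}. At $\theta=0$, writing $R=R_0$, we have $\dot R=RhR$ and
\[
 \dot B=Rh\,\psi(R)+\psi(R)\,hR+\tfrac i2\bigl(\partial_\xi(Rh\,\partial_yR)-\partial_y(Rh\,\partial_\xi R)\bigr).
\]
The last term has integral zero, since $Rh\,\partial_\xi R=-yRhRN'R$ vanishes at $y=0$ and at infinity. For $\phi=r^2$ and for $\phi=\psi$, formula \eqref{E-phi} gives $\E(\phi(R))=2\,\E(R\phi(R))$. So the derivatives of $\tau(hw\,\E R^2)$ and $\tau(hw\,\E B)$ both have the form
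\[
 -2\cT\bigl(h^2R\phi(R)\bigr)+2\cT\bigl(hRh\phi(R)\bigr)=-\cT\bigl([R,h]^*[\phi(R),h]\bigr)=:-Q(\phi).
\]
Hence $\ddot S=Q(r^2)$ and $\ddot W=-Q(\frac12r^2-\psi)$.

The commutator $[\phi(R),h]$ is obtained from $[R,h]$ by applying the divided difference of $\phi$, evaluated on left and right multiplication by $R$. Therefore $Q(\phi)\ge0$ whenever $\phi$ is non-decreasing on $[0,1]$. Moreover $Q(r^2)>0$, because $R$ is injective and $[R,h]\ne0$. It remains to note that $(\frac12r^2-\psi)'=r(1-3r+4r^2)$ lies between $\frac7{16}r$ and $2r$.
\end{proof}

The last inequality of Theorem \ref{T-Mor} is the extremal theorem in the limit of large rank. At finite rank it fails, even close to the hyperbolic metric.

\begin{theorem}[Absence of extrema]\label{T-unb}
For every $s$ and every $\epsilon>0$, the function $\log\Det\Delta_{s,k}$ is unbounded above and below on the set of $h=h^*\in\cA$ with $\tau(e^{-h})=1$ and operator norm $\|h\|<\epsilon$. The trace $\Lambda_s$ is not continuous in the operator norm.
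\end{theorem}

This is proved in Section \ref{S5}. We do not know whether the local part $\kappa S+W$ by itself is bounded below.

\section{Operator-valued symbols and their calculus}\label{S2}

Constants may depend on $\Gamma,t,s$ and on bounds for $h$ and $a$ in $\cA$.

\subsection{Weighted spaces}\label{SS-w}
Rotations preserve the spaces $H^m$ and the condition \eqref{E-A}, so in estimates we may take $\xi=0$. Put $\omega=i\frac{1+z}{1-z}$, $v=\Im\omega$, and $f(z)=(1-z)^{-t}\Phi(\omega)$. Then $N$ becomes $-2i\partial_\omega$, and $|\ip{\ve_z,f}|=|\Phi|\,v^{t/2}$. By the Paley--Wiener theorem, as quadratic forms,
\begin{equation}\label{E-PW}
 T_{\phi(v)}=\int_0^\infty\phi(v)\,e^{-vN}v^{t-2}dv\Big/\int_0^\infty e^{-vN}v^{t-2}dv .
\end{equation}
In particular $T_v=(t-1)N^{-1}$. Since $v$ is the Poisson kernel, this proves the second formula in \eqref{E-N}.

For $f\in H_t$ define the possibly infinite norms
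\[
 \|f\|_{a,j}^2=\int|\Phi|^2\,v^{t-2a}\,|\omega+i|^{2j}\,d\nu .
\]
By \eqref{E-PW}, $\|f\|_{a,0}\asymp\|N^af\|$ for $2a<t-1$. Since $1-|z|^2=4v/|\omega+i|^2$, we also have $\|f\|_{m,2m}\asymp\|f\|_m$ for $2m<t-1$. Since $v\le|\omega+i|$,
\begin{equation}\label{E-mono}
 \|f\|_{a-1,j-1}\le\|f\|_{a,j}.
\end{equation}
The functions $\log v$ and $\log|\omega+i|$ are $1$-Lipschitz for $d$. By the Schur test, elements of $\cA$ are therefore bounded for $\|\cdot\|_{a,j}$ when $|a|+j\le100$. In particular they are bounded on $H^m$ for $m\le33$.

\subsection{The leading symbol of the resolvent}
For $y\ge0$, $\lambda\ne0$ and $|\arg\lambda|\le3\pi/4$ we put
\[
 R(y,\xi,\lambda)=(yN_\xi+\lambda w)^{-1},
\]
and define $B(y,\xi,\lambda)$ by \eqref{E-RB}. The functions of Section \ref{S1} correspond to $\lambda=1$.

\begin{lemma}\label{L-res}
For integers $1\le m\le33$,
\[
 |\lambda|\,\|Rf\|_m+y\,\|Rf\|_{m-1}\le C\|f\|_m .
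\]
\end{lemma}

\begin{proof}
Assume $y>0$, the other case being trivial. By \eqref{E-mono} it suffices to prove
\begin{equation}\label{E-ind}
 |\lambda|\,\|Rf\|_{a,j}+y\,\|Rf\|_{a+1,j}\le C\|f\|_{a,j},\qquad f\in H_t,
\end{equation}
for integers with $|a|\le33$ and $0\le j\le a+33$.

Let $j=0$. Since $yNR=1-\lambda wR$, only the first term needs to be estimated. For $a=0$ use $R=k(ykNk+\lambda)^{-1}k$. On $\Dom N$ one has $NRw=wRN$, because $y$ times either side is $w-\lambda wRw$. The resulting formula $NRf=wRNw^{-1}f$ gives the cases $a>0$ by induction. The cases $a<0$ follow by duality.

Let $j\ge1$, and put $u=Rf$. For $\epsilon>0$ consider the bounded holomorphic function
\[
 \phi(\omega)=\frac{\omega+i}{1-i\epsilon(\omega+i)} .
\]
It satisfies $|\phi|\le|\omega+i|$ and $|\phi'|\le1$. Hence $\phi u\in\Dom N$ and
\[
 (yN+\lambda w)(\phi u)=\phi f-2iy\,\phi'u+\lambda[w,\phi]u .
\]
Furthermore $|\phi(\omega)-\phi(\omega')|\le|\omega-\omega'|\le v'e^{d(\omega,\omega')}$, so the Schur test gives $\|[w,\phi]u\|_{a,j-1}\le C\|u\|_{a-1,j-1}$. The $(a,j-1)$-norm of the right side is thus at most
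\[
 \|f\|_{a,j}+2y\|u\|_{a,j-1}+C|\lambda|\,\|u\|_{a-1,j-1}.
\]
This is bounded by $C\|f\|_{a,j}$, by \eqref{E-ind} for $(a-1,j-1)$ and \eqref{E-mono}. Now apply \eqref{E-ind} for $(a,j-1)$ to estimate $\phi u$, and let $\epsilon\to0$, using Fatou's lemma.
\end{proof}

Let $\mathfrak B$ be the space of bounded operators $H^{33}\to H^{12}$, and put
\[
 R_1=(\kappa-\tfrac12)R^2+B .
\]

\begin{lemma}\label{L-words}
For $\alpha\le3$ and $\beta\le4$, in the norm of $\mathfrak B$,
\begin{equation}\label{E-symb}
 \partial_y^\alpha\partial_\xi^\beta R=O\bigl((y+|\lambda|)^{-1-\alpha}\bigr),\qquad
 \partial_y^\alpha\partial_\xi^\beta X=O\bigl((y+|\lambda|)^{-2-\alpha}\bigr),
\end{equation}
where $X$ is any of $R^2$, $RwR$, $B$. For $\lambda=1$ the operators $\E(R^2)$ and $\E(B)$ belong to $\cM_t$.
\end{lemma}

\begin{proof}
We have $\partial_yR=-RNR$ and $\partial_\xi R=-yRN'R$. Each factor $R$, and each factor $N$ or derivative of $N$, maps $H^m$ to $H^{m-1}$. The expressions in question are sums of products of at most $5+2\cdot7=19$ such factors. By the resolvent identity, a further loss of two suffices to justify the differentiation in norm. So \eqref{E-symb} follows from Lemma \ref{L-res}.

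The function $R^2$ is $\Gamma$-equivariant. So is $B$, because
\begin{equation}\label{E-form}
 B\,dy\wedge d\xi=\tfrac i2\,dR\wedge dY\,R .
\end{equation}
Hence both integrals are elements of $\mathfrak B$ which commute with $\Gamma$. The pointwise bound in the Bergman space of weight $t-2m$ reads
\begin{equation}\label{E-pt}
 |\ip{\ve_z,f}|\le Ce^{-m\,d(0,z)}\|f\|_m .
\end{equation}
It shows that their kernels are $O(e^{-12d(z,z')})$ for $z'\in F$, and by invariance for all $z'$. By the Schur test they are bounded operators.
\end{proof}

\subsection{Quantization}
We identify an operator $x:H_s\to H_t$ with the sequence $x_n=xe_n$ in $H_t$, and put $y_n=n+s/2$. Let $q(y,\xi)$ be a function of $y\ge(s-1)/2$ and $\xi$, with values in a Banach space and Fourier coefficients $\hat q_j(y)$. Its quantization is the matrix
\[
 \Op(q)_{n'n}=\hat q_{n'-n}\Bigl(\frac{y_n+y_{n'}}2\Bigr),\qquad n,n'\ge0 .
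\]
For $\rho=\rho_{-1}e^{-i\xi}+\rho_0+\rho_1e^{i\xi}$ let $Z_\rho$ be the tridiagonal matrix $\rho_{-1}L_-+\rho_0L_0+\rho_1L_+$, formed with the generators for the parameter $s$. The coefficients $\rho_i$ may be bounded operators between Banach spaces. In this notation \eqref{E-Om} reads
\begin{equation}\label{E-OmZ}
 \Omega=Z_N-(\kappa-\tfrac12).
\end{equation}

\begin{lemma}\label{L-comp}
Let $r\ge0$ and $0<p\le2$. Suppose that $\|\partial_y^\alpha\partial_\xi^\beta q\|\le y^{-\alpha}(y+r)^{-p}$ for $\alpha\le2$, $\beta\le3$. Then
\[
 Z_\rho\Op(q)=\Op\Bigl(y\rho q+\tfrac i2\,(y\rho'\,\partial_yq-\rho\,\partial_\xi q)\Bigr)+E,
\]
where, uniformly in $r$,
\[
 \|E_{n'n}\|\le\frac{C\max\|\rho_i\|}{(1+|n'-n|)^2\;y_{n'}\,(y_{n'}+r)^{p}} .
\]
For scalar symbols the same holds for $\Op(q)Z_\rho$, with $-\frac i2$ in place of $\frac i2$ and with $n,n'$ interchanged in the bound.
\end{lemma}

\begin{proof}
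Put $y=(y_n+y_{n'})/2$, so that $y\ge y_{n'}/2$. For $m\in\{0,\pm1\}$ let $l=n'-m-n$. The entry of $Z_\rho$ in position $(n',n'-m)$ is
\[
 \rho_m\bigl(y_{n'}-\tfrac m2+O(y_{n'}^{-1})\bigr)=\rho_m\bigl(y+\tfrac l2+O(y_{n'}^{-1})\bigr).
\]
This remains true for $n'-m=-1$, if the entry is read as zero. It multiplies
\[
 \hat q_l(y-\tfrac m2)=\hat q_l(y)-\tfrac m2\,\partial_y\hat q_l(y)+O\bigl((1+|l|)^{-3}y^{-2}(y+r)^{-p}\bigr).
\]
Summed over $m$, the terms $\rho_m(y\hat q_l-\frac m2y\,\partial_y\hat q_l+\frac l2\hat q_l)$ give the stated symbol. All other terms satisfy the bound for $E$. The last assertion follows by taking adjoints.
\end{proof}

\section{The parametrix for the resolvent and the heat operator}\label{S3}

Appendix \ref{App} associates with a bounded matrix $Q:\ell^2(H^{33})\to\ell^2(H^1)$ a bounded operator $Q^\Gamma$ on $\cH_s$. It is obtained by cutting off to $F$, applying $Q$, and summing over $\Gamma$. We use its properties as listed in Theorem \ref{T-trace}.

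\begin{prop}\label{P-res}
For $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$, the operator
\[
 (\Delta_s+\lambda w)^{-1}-\Op(R+R_1)^\Gamma
\]
has trace norm $O(|\lambda|^{-2}\log2|\lambda|)$.
\end{prop}

\begin{proof}
The definition of $R_1$ says that
\[
 (yN+\lambda w)R_1-(\kappa-\tfrac12)R+\tfrac i2\,(yN'\partial_yR-N\partial_\xi R)=0 .
\]
Apply Lemma \ref{L-comp} with $\rho=N$ and $r=|\lambda|$, to $R$ with $p=1$ and to $R_1$ with $p=2$. By \eqref{E-OmZ} we get $(\Omega+\lambda w)\Op(R+R_1)=1+E$. Here $E$ consists of the two remainders, and of the quantization of
\[
 -(\kappa-\tfrac12)R_1+\tfrac i2(yN'\partial_yR_1-N\partial_\xi R_1).
\]
By \eqref{E-symb}, as operators $H^{33}\to H^{11}$,
\[
 \|E_{n'n}\|\le C(1+|n'-n|)^{-2}\,y_{n'}^{-1}(y_{n'}+|\lambda|)^{-1}.
\]
These bounds add up to $O(|\lambda|^{-1}\log2|\lambda|)$, which by Theorem \ref{T-trace}(3) bounds the trace norm of $E^\Gamma$.

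The entries of $\Op(R+R_1)$ are $O((1+|n'-n|)^{-2}y_{n'}^{-1})$. Parts (1) and (2) of the same theorem therefore give $(\Delta_s+\lambda w)\Op(R+R_1)^\Gamma=1+E^\Gamma$. Multiply on the left by $(\Delta_s+\lambda w)^{-1}=k(\Delta_{s,k}+\lambda)^{-1}k$, which has norm $O(|\lambda|^{-1})$.
\end{proof}

Let $\mathcal L$ be the contour, oriented upwards, made of the rays $\arg\lambda=\pm3\pi/4$, $|\lambda|\ge1$, and the arc of the unit circle through $1$. Put
\[
 q^0=\frac1{2\pi i}\int_{\mathcal L}e^\lambda R\,d\lambda=k\,e^{-ykNk}\,k,\qquad
 q^1=\frac1{2\pi i}\int_{\mathcal L}e^\lambda R_1\,d\lambda .
\]
After an integration by parts, $R$ may be replaced by $RwR$ in the first integral. So \eqref{E-symb} gives, in $\mathfrak B$,
\begin{equation}\label{E-q}
 \partial_y^\alpha\partial_\xi^\beta q^i=O\bigl((1+y)^{-2-\alpha}\bigr),\qquad\alpha\le3,\ \beta\le4 .
\end{equation}
The symbols $R$ and $R_1$ are homogeneous in $(y,\lambda)$, of degrees $-1$ and $-2$. Integrating Proposition \ref{P-res} against $e^{u\lambda}$ over $u^{-1}\mathcal L$, we obtain, in trace norm,
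\[
 k\,e^{-u\Delta_{s,k}}\,k=\Op\bigl(q^0(uy,\xi)+u\,q^1(uy,\xi)\bigr)^\Gamma+O(u\log\tfrac1u).
\]

\section{The sum over $\Gamma$ and the proof of Theorem \ref{T-curv}}\label{S4}

Put $b=k^{-1}ak^{-1}$ and $f^i_\gamma=\tr_F(\pi_t(\gamma)\,b\,q^i)$. By \eqref{E-pt} and \eqref{E-q},
\begin{equation}\label{E-f}
 |\partial_y^\alpha\partial_\xi^\beta f^i_\gamma|\le C|\gamma|^{-12}(1+y)^{-2-\alpha},\qquad\alpha\le3,\ \beta\le4 .
\end{equation}
Since $q^0(0,\xi)=k^2$, the value $f^0_\gamma(0)=\tr_F(\pi_t(\gamma)k^{-1}ak)$ does not depend on $\xi$. Theorem \ref{T-trace}(3) gives
\[
 \Tr\bigl(ae^{-u\Delta_{s,k}}\bigr)=\sum_\gamma I_\gamma(u)+O(u\log\tfrac1u),
\]
with
\[
 I_\gamma(u)=\tr\Bigl(V_\gamma\Op\bigl(f^0_\gamma(uy,\xi)+uf^1_\gamma(uy,\xi)\bigr)\Bigr).
\]
Here $V_\gamma$ is the complex conjugate of the matrix of $\pi_s(\gamma)$.

\subsection{The contribution of the identity}
By the midpoint rule, a function $f$ with the decay \eqref{E-f} satisfies
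\[
 \sum_{n\ge0}f(uy_n)=\frac1u\int_0^\infty f\,dy-\frac{s-1}2f(0)+O(u).
\]
On $H^1\subset\Dom N^{-1}$ we have $\int_0^\infty q^0dy=N^{-1}$. The function $\int_0^\infty R_1\,dy$ is holomorphic in $\lambda$ and homogeneous of degree $-1$. It is therefore a constant multiple of $\lambda^{-1}$, and $\int_0^\infty q^1dy=\int_0^\infty R_1|_{\lambda=1}\,dy$. Using \eqref{E-N} and $\tr_F=(t-1)(g-1)\tau$ on $\cM_t$, we find
\[
 I_1(u)=(g-1)\Bigl(\frac{\tau(b)}u-\kappa\,\tau(a)+\tau\bigl(b\,\E(R_1)\bigr)\Bigr)+O(u).
\]
These are the first two terms of \eqref{E-heat}.

\subsection{The contribution of the hyperbolic elements}
For a scalar symbol $f$ let $\|f\|_*$ be the supremum of $y^{\alpha-1/2}|\partial_y^\alpha\partial_\xi^\beta f|$ over $y\ge(s-1)/2$, $\xi$, $\alpha\le3$ and $\beta\le4$.

\begin{lemma}\label{L-hyp}
Suppose that these derivatives of $f$ are $O(y^{-2-\alpha})$ at infinity. Then for $\gamma\ne1$,
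\[
 |\tr(V_\gamma\Op(f))|\le C|\gamma|^6\,\|f\|_* .
\]
\end{lemma}

\begin{proof}
The matrices $L_0,L_\pm$ are real, so $V=V_\gamma$ represents the mirror image $\bar\gamma$ of $\gamma$. Write $\bar\gamma=\sigma\gamma_0\sigma^{-1}$, where $\gamma_0$ translates along the real diameter and $\sigma0$ is the point of the axis of $\bar\gamma$ nearest to $0$. Let $\delta=d(0,\sigma0)$. The lengths $\ell=\ell(\gamma)$ are bounded below, and $\sinh(d(0,\gamma0)/2)=\cosh\delta\,\sinh(\ell/2)$. Hence $e^\delta\le C|\gamma|^{1/2}$.

The elements $N_0$ and $N_\pi$ are eigenvectors of $\operatorname{Ad}\gamma_0$ with eigenvalues $e^{\pm\ell}$, and their sum is $4L_0$. So $L_0$ is the image under $\operatorname{Ad}\gamma_0^{-1}-1$ of a uniformly bounded element. Conjugating by $\sigma$, we obtain trigonometric polynomials $\rho,\eta$ of degree at most one such that
\[
 V^*Z_\eta V-Z_\eta=Z_\rho,\qquad\rho=\cosh\delta-\sinh\delta\,\cos(\xi-\xi_0)\ge e^{-\delta},
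\]
and all their coefficients are $O(e^\delta)$.

For a finite matrix $X$ it follows that $\tr(VZ_\rho X)=\tr(V[X,Z_\eta])$. By continuity this holds whenever $\sum(y_n+y_{n'})|X_{n'n}|<\infty$. In particular it holds for $X=\Op(q)$ with $q=f/(y\rho)$. Lemma \ref{L-comp}, with $r=0$ and $p=\frac12$, now gives
\[
 \tr(V\Op(f))=\tr(V\Op(Df))+\tr(VE),
\]
where $E$ has summable entries and
\[
 Df=-\tfrac i2\bigl((\rho+2\eta)'\,y\,\partial_y-(\rho+2\eta)\,\partial_\xi\bigr)\frac f{y\rho}.
\]
Repeat the argument with $Df$ in place of $f$ and $p=\frac32$. The symbol $D^2f$ and its first two $\xi$-derivatives are $O(y^{-3/2})$, so $\Op(D^2f)$ has summable entries too. Since $V$ is unitary, the three sums of entries bound the trace.

It remains to follow the constants. Each term is bounded by $\|f\|_*$ times a product of at most two factors coming from $\rho$ or $\eta$, and at most two factors $1/\rho$. Each of these is $O(e^\delta)$. At most four $\xi$-derivatives fall on the factors $1/\rho$, and each costs $O(e^{2\delta})$. The total is $O(e^{12\delta})=O(|\gamma|^6)$.
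\end{proof}

By \eqref{E-f}, the symbol $f^0_\gamma(uy,\xi)-f^0_\gamma(0)e^{-uy}+uf^1_\gamma(uy,\xi)$ has $*$-norm $O(|\gamma|^{-12}u^{1/2})$. Hence
\[
 I_\gamma(u)=f^0_\gamma(0)\,\tr(V_\gamma e^{-uL_0})+O(|\gamma|^{-6}u^{1/2}).
\]
The operator $V_\gamma e^{-uL_0}$ is $f\mapsto(\phi_u')^{s/2}f\circ\phi_u$, where $\phi_u=e^{-u}\bar\gamma^{-1}$ maps the closed disc into its interior. By the holomorphic Lefschetz formula its trace is $m_u^{s/2}/(1-m_u)$, where $m_u$ is the multiplier of $\phi_u$ at its fixed point in $\D$. As $u\to0$ this point tends to the attracting fixed point of $\bar\gamma^{-1}$. With our choice of lift the trace therefore tends to $\Theta_s(\gamma)$. Lemma \ref{L-hyp}, applied to $e^{-uy}-e^{-u'y}$ with $u'\to0$, shows that the error is $O(|\gamma|^6u^{1/2})$. Summing over $\gamma$, we obtain
\[
 \sum_{\gamma\ne1}I_\gamma(u)=\Lambda_s(k^{-1}ak)+O(u^{1/2}).
\]

\subsection{The trace property}
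The series \eqref{E-Lam} converges absolutely by \eqref{E-pt}. Let $\Pi=T_{1_F}$, so that $\tr_F=\tr(\Pi\,\cdot)$ and $\sum_\gamma\pi_t(\gamma)\Pi\pi_t(\gamma)^*=1$. For $a\in\cA$, the Hilbert--Schmidt norms of $a_\gamma=\Pi^{1/2}\pi_t(\gamma)a\Pi^{1/2}$ are summable. Put $\Theta_s(1)=0$, and extend $\Theta_s$ to all lifts so that $\Theta_s(\gamma)\pi_t(\gamma)$ is independent of the lift. It is then a bounded class function. Inserting the partition of unity between $a$ and $a'$ gives
\[
 \Lambda_s(aa')=\sum_{\gamma_1,\gamma_2}\Theta_s(\gamma_1\gamma_2)\,\tr(a_{\gamma_1}a'_{\gamma_2}),
\]
where $\gamma_1\gamma_2$ is the product of the lifts. This expression is symmetric in $a$ and $a'$. Hence $\Lambda_s(k^{-1}ak)=\Lambda_s(a)$, and Theorem \ref{T-curv} is proved.\qed

\section{A bound for the anomaly and the proof of Theorem \ref{T-unb}}\label{S5}

For $a\in\cA$ let $\|a\|_\sharp$ be the norm on $L^2(\D,\nu)$ of the integral operator with kernel $|a(z,z')|$. This norm is submultiplicative and dominates the operator norm. We show that $S$ and $W$ are bounded on a $\sharp$-ball, and that $\Lambda_s$ is not.

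\begin{lemma}\label{L-W}
The functionals $S$ and $W$ are bounded on $\{h=h^*\in\cA:\|h\|_\sharp\le\frac14\}$.
\end{lemma}

\begin{proof}
In this proof constants depend only on $\Gamma$ and $t$. By \eqref{E-RwR} and \eqref{E-dS} it suffices to show that $|\tau(b\,\E B_h)|\le C\|b\|$ for $b\in\cA$ and $h$ in the ball.

By \eqref{E-PW}, $R_0$ is the Toeplitz operator with symbol
\[
 \phi_z(Y)=\int_0^{v/y}\Bigl(1-\frac{ry}v\Bigr)^{t-2}e^{-r}\,dr\ \in(0,1).
\]
This is a strictly monotone function of $ty/v=\ip{\ve_z,Y\ve_z}$, which is linear in $Y$. For $z\ne z'$ the two linear forms are independent, and a line which misses the origin meets $\cC$ at most twice. So the map $(\phi_z,\phi_{z'}):\cC\to(0,1)^2$ is at most two-to-one, and
\begin{equation}\label{E-two}
 \int_\cC|d\phi_z\wedge d\phi_{z'}|\le2 .
\end{equation}

Let $w=1+p$, with $p$ small in $\cA$. By Lemma \ref{L-res} we may substitute $R=\sum_n(-1)^nR_0(pR_0)^n$ in \eqref{E-form} and integrate term by term. The part $\beta_n(p)$ of degree $n$ of $\tau(b\,\E B)$ is a sum of at most $(n+1)^2$ monomials. Those in which $d$ falls on the factor $R_0$ next to $dY$ contain $B_0=\psi(R_0)$. Since $\cT$ is a trace, they are bounded by $\frac16\|b\|\|p\|^n$.

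In the others we use $R_0\,dY\,R_0=-dR_0$. Up to a constant they become integrals, over $z\in F$ and $z_0,\dots,z_n\in\D$, of
\[
 b(z,z_0)\,p(z_0,z_1)\cdots p(z_{n-1},z_n)\,\ip{\ve_{z_n},\ve_z}
 \int_\cC\Bigl(\prod_{l\ne i,j}\phi_{z_l}\Bigr)d\phi_{z_i}\wedge d\phi_{z_j}.
\]
The functions $b(z,\cdot)$ and $\ip{\ve_\cdot,\ve_z}$ have $L^2$-norms at most $\|b\|$ and $1$. Together with \eqref{E-two} this gives
\[
 |\beta_n(p)|\le C(n+1)^2\,\|b\|\,\|p\|_\sharp^n .
\]

Now let $\|h\|_\sharp\le\frac14$. For complex $|\theta|<2$ we have $\|e^{-\theta h}-1\|_\sharp\le e^{1/2}-1<1$. So $\sum_n\beta_n(e^{-\theta h}-1)$ is holomorphic there and bounded by $C\|b\|$. It equals $\tau(b\,\E B_{\theta h})$ for small real $\theta$. The latter function is real-analytic on $\mathbb R$, by Lemma \ref{L-res} and the Neumann series. Hence the two agree at $\theta=1$.
\end{proof}

\begin{lemma}\label{L-Lam}
There are self-adjoint $h_n\in\cA$ with $\|h_n\|_\sharp\le C\sqrt n$ and $\Lambda_s(h_n)\ge cn$, where $c>0$.
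\end{lemma}

\begin{proof}
Every closed hyperbolic surface has a point of injectivity radius at least $\operatorname{arcsinh}1$ \cite[Theorem 4.1.6]{Bus}. Let $o\in\D$ lie over such a point. Then $\cosh(d(o,\delta o)/2)\ge\sqrt2$ for $\delta\ne1$. By comparison of areas, at most $12x^2$ elements $\delta$ satisfy $\cosh(d(o,\delta o)/2)\le x$. Therefore
\begin{equation}\label{E-half}
 \sum_{\delta\ne1}|\ip{\ve_o,\ve_{\delta o}}|\le\frac{12t}{t-2}\,2^{1-t/2}<\frac12 .
\end{equation}

For $\gamma\ne1$ consider the Poincar\'e series
\[
 A_\gamma=\sum_{\delta\in\Gamma}\pi_t(\delta)\,\pi_t(\gamma)^*(\ve_o\otimes\ve_o^*)\,\pi_t(\delta)^*\ \in\cA .
\]
Since $\Theta_s$ is a class function, unfolding gives
\[
 \Lambda_s(A_\gamma)=\sum_{\gamma'\ne1}\Theta_s(\gamma')\,\ip{\ve_o,\pi_t(\gamma')\pi_t(\gamma)^*\ve_o}.
\]
Let $c$ be the maximum of $\Theta_s$. It is attained on the elements of minimal translation length. For such $\gamma$, \eqref{E-half} gives $\Re\Lambda_s(A_\gamma)\ge c/2$. As $\Lambda_s(a^*)=\overline{\Lambda_s(a)}$, we get $\Lambda_s(A_\gamma+A_\gamma^*)\ge c$.

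Fix such a $\gamma$, and an element $\delta_0$ which does not commute with it. A two-generator subgroup of a surface group of genus at least two is free. Hence the conjugates $\gamma_i=\delta_0^i\gamma\delta_0^{-i}$ freely generate a free group. Put $h_n=\sum_{i=1}^n(A_{\gamma_i}+A_{\gamma_i}^*)$. Then $\Lambda_s(h_n)\ge cn$.

The kernel $\Xi(z,\delta)=|\ip{\ve_z,\ve_{\delta o}}|$ defines a bounded operator $\ell^2(\Gamma)\to L^2(\D,\nu)$, by the Schur test. The function $|h_n(z,z')|$ is dominated by the kernel of $\Xi\sum_i(\varrho(\gamma_i)+\varrho(\gamma_i)^{-1})\,\Xi^*$, where $\varrho$ is the right regular representation. By Kesten's theorem \cite{Kes} the sum in the middle has norm $2\sqrt{2n-1}$.
\end{proof}

To prove Theorem \ref{T-unb}, take $h=\pm\epsilon'n^{-1/2}h_n$, with $\epsilon'>0$ so small that $\|h\|_\sharp<\min(\frac14,\frac\epsilon2)$ for all $n$. Then $\Lambda_s(h)\to\pm\infty$. By Lemma \ref{L-W}, all other terms in Theorem \ref{T-det} stay bounded. Adding the scalar $\log\tau(e^{-h})$ to $h$ normalizes the area. It at most doubles $\|h\|$, and it changes $\log\Det\Delta_{s,k}$ by $\zeta_k(0)$ times that scalar, which is bounded.\qed

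\appendix
\section{Poincar\'e series and the trace formula}\label{App}

We use the spaces $\ell^2(H^m)$ of sequences $(x_n)$, that is, of operators $x:H_s\to H_t$ for which $L_0^mx$ is Hilbert--Schmidt. Recall that $\Pi=T_{1_F}$. The map $JT=\Pi^{1/2}T$ is an isometry $\cH_s\to\ell^2(H_t)$. The entries of $\Pi$ decay exponentially, so $\Pi^{1/2}:H_t\to H^m$ is of trace class for every $m$.

\subsection{Poincar\'e series}
Let $\phi=(1-|z|^2)^2$. Comparing eigenvalues gives $L_0^{-2}\le CT_\phi$, and $\sum_\gamma\phi\circ\gamma$ is bounded. For $T\in\cE_s$ it follows that
\[
 \tr(L_0^{-2}TT^*)\le C\int_\D\phi(z)\,(TT^*)(z,z)\,d\nu\le C'\,\ip{T,T}.
\]
So $T\mapsto L_0^{-1}T$ extends to a bounded map $\cH_s\to\ell^2(H_t)$. It is injective, because $J$ factors through it. By duality there is a bounded operator
\[
 \cP:\ell^2(H^1)\to\cH_s,\qquad\ip{T,\cP x}=\tr(T^*x)\quad(T\in\cE_s).
\]
From this definition, $\cP\Pi^{1/2}J=1$, and $\cP a=a\cP$ for $a\in\cA$.

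If $x$ is a finite matrix, the series $\sum_\gamma U(\gamma)x$ converges weakly to an element of $\cE_s$, since $\sum_\gamma\pi(\gamma)L_0^{-2}\pi(\gamma)^*$ is bounded on $H_t$ and on $H_s$. Unfolding shows that the sum is $\cP x$. Hence
\begin{equation}\label{E-JP}
 J\cP=\sum_\gamma\Pi^{1/2}U(\gamma)\qquad\text{on }\ell^2(H^2),
\end{equation}
the terms having norm $O(|\gamma|^{-2})$ by \eqref{E-pt}.

\begin{proof}[Proof of Proposition \ref{P-Lap}]
The matrix entries of $T_f$ are non-zero multiples of the moments of the finite measure $f\,(1-|z|^2)^{(t+s)/2}d\nu$, with $f$ written in the standard trivialization over $\D$. This gives injectivity.

Put $\hat T(\sigma)=\ip{\pi_t(\sigma)e_0,T\pi_s(\sigma)e_0}$. This makes sense for all $T\in\cH_s$, and unfolding gives $\ip{T_f,T}=\int_F\bar f\,\hat T\,d\nu$. The maps $f\mapsto T_f$ and $T\mapsto\hat T$ are $G$-equivariant on bounded functions and bounded operators, so they intertwine the Casimir operators. Thus $\widehat{T_f}$ lies in the same eigenspace as $f$, which gives orthogonality.

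If $T$ is orthogonal to all $T_f$, then $\hat T=0$. The sesquiholomorphic kernel of $T$ then vanishes on the diagonal, so $T=0$.
\end{proof}

\subsection{The trace formula}
For a bounded matrix $Q:\ell^2(H^{33})\to\ell^2(H^1)$ put $Q^\Gamma=\cP Q\,\Pi^{1/2}J$.

\begin{theorem}\label{T-trace}
\begin{enumerate}
\item One has $1^\Gamma=1$, and $(aQ)^\Gamma=aQ^\Gamma$ for $a\in\cA$.
\item If the matrix $(y_{n'}Q_{n'n})$ is bounded from $\ell^2(H^{33})$ to $\ell^2(H^2)$, then $Q^\Gamma$ maps into $\Dom\Delta_s$, and $\Delta_sQ^\Gamma=(\Omega Q)^\Gamma$.
\item If $\sum\|Q_{n'n}\|_{H^{33}\to H^2}<\infty$, then the trace norm of $Q^\Gamma$ is at most a constant times this sum, and
\[
 \Tr Q^\Gamma=\sum_{\gamma\in\Gamma}\sum_{n,n'}\overline{\pi_s(\gamma)_{nn'}}\;\tr_F\bigl(\pi_t(\gamma)Q_{n'n}\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) was noted above. If $\nabla^*\nabla f=\lambda f$ and $x$ is a finite matrix, equivariance gives $\tr(T_f^*\Omega x)=\lambda\tr(T_f^*x)$. Hence $\Delta_s\cP x=\cP\Omega x$. Since $\Delta_s$ is closed, this extends to all $x$ with $\sum y_n^2\|x_n\|_2^2<\infty$, which proves (2).

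Under the hypothesis of (3), $Q\Pi^{1/2}:\ell^2(H_t)\to\ell^2(H^2)$ is of trace class, with the stated bound. Thus $\Tr Q^\Gamma=\Tr(J\cP Q\Pi^{1/2})$. Insert \eqref{E-JP} and use $(U(\gamma)x)_n=\sum_{n'}\overline{\pi_s(\gamma)_{nn'}}\,\pi_t(\gamma)x_{n'}$.
\end{proof}

\end{document}
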